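\documentclass[11pt]{article}
\usepackage[a4paper,top=3cm,bottom=3cm,inner=2.54cm,outer=2.54cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks,linkcolor=blue]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{fact}{Fact}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\newtheorem*{eg}{Example}
\newenvironment{pf}[1][]{\par\noindent{\it Proof#1.}\ }{\hfill\qed\par\vspace{0.5em}}
\numberwithin{equation}{section}
\setlist[enumerate]{label=$(\arabic*)$}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\TT}{\mathbb T}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\OO}{\mathrm O}
\newcommand{\UU}{\mathrm U}
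\newcommand{\HC}{\mathcal{HC}}
\newcommand{\DD}{\mathcal D}
\newcommand{\Cas}{\mathsf C}
\newcommand{\Tp}{\mathrm T}
\newcommand{\ve}{\varepsilon}
\renewcommand{\det}{\mathrm{det}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Tran}{Tran}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}

\title{On a comparison functor between real and $p$-adic symplectic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We give an exact functor from Harish-Chandra modules of $\Sp_{2n}(\R)$ to representations of $p$-adic symplectic groups, and prove that it commutes with endoscopic transfer. It matches Langlands parameters and Arthur packets, together with their internal labels, and it reaches every $p$-adic Arthur packet whose parameter is trivial on the Weil group. It carries extremal $\mathfrak n$-homology to the Jacquet functor. This provides the bridge asked for by Huang (2025). The Hecke algebra action behind the functor goes back to Etingof--Freund--Ma and Ciubotaru--Trapa.
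\end{abstract}

\tableofcontents

\section{Introduction}

Let $F$ be a $p$-adic field. A Langlands or Arthur parameter of $\Sp_{2n}$, over $\R$ or over $F$, is viewed as an orthogonal representation of dimension $2n+1$ and determinant one. Write $S_a$ for the irreducible representation of $\SL_2(\C)$ of dimension $a$, and $R_a$ for the representation of $W_\R$ induced from $z\mapsto (z/|z|)^{a-1}$. Thus $R_1=1\oplus\sgn$, and for $a\geqslant2$, $R_a$ is the parameter of the discrete series of $\GL_2(\R)$ of lowest weight $a$.

All parameters in this article are assumed to be \emph{real}, in the following sense. Over $\R$, a Langlands parameter is a sum of terms $|\cdot|^x$, $\sgn|\cdot|^x$, $R_a|\cdot|^x$ with $x\in\R$. Over $F$, it is a sum of terms $|\cdot|^x\boxtimes S_a$ with $x\in\R$. An Arthur parameter is a sum of terms $\phi\boxtimes S_b$, where $\phi$ is one of these with $x=0$. Define an additive operation $\flat$ from parameters over $\R$ to parameters over $F$ by
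\[
(|\cdot|^x)^\flat=|\cdot|^x\boxtimes S_1,\qquad
(\sgn|\cdot|^x)^\flat=0,\qquad
(R_a|\cdot|^x)^\flat=|\cdot|^x\boxtimes S_a,\qquad
(\phi\boxtimes S_b)^\flat=\phi^\flat\boxtimes S_b .
\]
Call $\ell(\psi):=\dim\psi^\flat$ the \emph{level} of $\psi$. A self-dual $\psi$ has determinant $\sgn^{\dim\psi+\ell(\psi)}$. So a parameter of $\Sp_{2n}(\R)$ has odd level $2m+1$, and $\psi^\flat$ is a parameter of $\Sp_{2m}(F)$.

Let $A_\psi$ be the component group of the centralizer of $\psi$ in $\OO_{2n+1}(\C)$. A \emph{label} of $\psi$ is a character $\ve$ of $A_\psi$ which is trivial on $-1$. It attaches a sign to each irreducible orthogonal summand of $\psi$. If this sign is $+1$ on all summands $\sgn\boxtimes S_b$, then $\ve$ defines a label $\ve^\flat$ of $\psi^\flat$. Otherwise, any representation indexed by $\ve^\flat$ is understood to be zero. Over both fields, $I(\phi,\ve)$ denotes a standard module and $L(\phi,\ve)$ its Langlands quotient. We write $\pi(\psi,\ve)$ for the sum of the members of the Arthur packet $\Pi_\psi$ with label $\ve$, counted with multiplicity. The Whittaker datum is fixed in Subsection \ref{ss:notation}.

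Let $\HC_n^m$ be the category of Harish-Chandra modules of $\Sp_{2n}(\R)$ whose irreducible factors are of the form $L(\phi,\ve)$ with $\ell(\phi)\geqslant 2m+1$. Let $\mathcal R_m$ be the category of smooth representations of $\Sp_{2m}(F)$ of finite length whose irreducible factors have real parameters. Our main result is the following.

\begin{thm}\label{thm:main}
For all $n,m\geqslant0$ there is an exact functor $\TT_m:\HC_n^m\to\mathcal R_m$ with these properties.
\begin{enumerate}
\item For every Arthur parameter $\psi$ of $\Sp_{2n}(\R)$ of level $2m+1$ and every label $\ve$, the representation $\pi(\psi,\ve)$ lies in $\HC_n^m$, and
\[\TT_m\,\pi(\psi,\ve)\cong\pi(\psi^\flat,\ve^\flat).\]
\item For every Langlands parameter $\phi$ of level $2m+1$ and every label $\ve$,
\[\TT_m\,I(\phi,\ve)\cong I(\phi^\flat,\ve^\flat),\qquad \TT_m\,L(\phi,\ve)\cong L(\phi^\flat,\ve^\flat).\]
Standard and irreducible modules of higher level are sent to zero.
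\item If $m\geqslant1$, then $\TT_{m-1}E_xX$ and $\Jac_{-x}\TT_mX$ have the same irreducible factors for all $X\in\HC_n^m$ and $x\in\R$.
\end{enumerate}
\end{thm}

Here $E_x$ is the translation functor that moves a coordinate $x$ of the infinitesimal character to $x+1$, and $\Jac_{x}$ is the $|\cdot|^x$-part of the normalized Jacquet functor. The functor is explicit. With $V=\C^{2n}$ the standard representation,
\begin{equation}\label{eq:T}
\TT_m(X)=\bigoplus_{\substack{c\equiv1\ (\mathrm{mod}\ 4),\ k\geqslant0\\ c^2+2k=2m+1}}\Hom_{\UU(n)}\big(\det^c,\,X\otimes V^{\otimes k}\big).
\end{equation}
Each summand is a module over the graded Hecke algebra of one Bernstein block of $\Sp_{2m}(F)$, and $c=1$ gives the Iwahori block. The theorem will follow from the compatibility of $\TT_m$ with endoscopic transfer, which is Theorem \ref{thm:transfer}.

\subsection{Application}

Every parameter over $F$ lifts to $\R$ without change of dimension or infinitesimal character. Define an additive operation $\sharp$ on Langlands parameters by $(|\cdot|^x\boxtimes S_1)^\sharp=|\cdot|^x$ and
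\[
(|\cdot|^x\boxtimes S_a)^\sharp=R_a|\cdot|^x\oplus\bigoplus_{i=1}^{a-2}\sgn|\cdot|^{x+\frac{a-1}2-i}\qquad(a\geqslant2).
\]
Define it on Arthur parameters by $(S_1\boxtimes S_b)^\sharp=1\boxtimes S_b$ and
\[
(S_a\boxtimes S_b)^\sharp=R_a\boxtimes S_b\ \oplus\ \sgn\boxtimes(S_{a-2}\otimes S_b)\qquad(a\geqslant2).
\]
Extend labels by $+1$ on the new summands. For $\pi=L(\phi,\ve)$ put $\pi^\sharp=L(\phi^\sharp,\ve)$.

\begin{cor}\label{cor:lift}
Every irreducible $\pi\in\mathcal R_n$ equals $\TT_n\pi^\sharp$. For every Arthur parameter $\psi$ of $\Sp_{2n}(F)$ that is trivial on $W_F$, and every real Langlands parameter $\phi$,
\[
[\pi(\psi,\ve):\pi]=[\pi(\psi^\sharp,\ve):\pi^\sharp],\qquad [I(\phi,\ve):\pi]=[I(\phi^\sharp,\ve):\pi^\sharp].
\]
In particular, $\pi\mapsto\pi^\sharp$ embeds $\Pi_\psi(\Sp_{2n}(F))$ in $\Pi_{\psi^\sharp}(\Sp_{2n}(\R))$ and preserves labels.
\end{cor}

Huang \cite[Subsections 1.1--1.2]{Hu25} describes two parallel stories. Over $\R$, an extremal component of $\mathfrak n$-homology lowers unipotent Arthur packets. Over $F$, a component of the Jacquet functor lowers anti-tempered Arthur packets. He asks for a comparison functor connecting them. By Theorem \ref{thm:main}(1), our functor sends the unipotent packet of $\psi=\bigoplus_i\sgn^{\epsilon_i}\boxtimes S_{m_i}$ onto the anti-tempered packet of $\bigoplus_{\epsilon_i=0}1\boxtimes S_1\boxtimes S_{m_i}$.

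It also connects the two lowering operations. Let $P$ be the standard parabolic subgroup with Levi component $\GL_1(\R)\times\Sp_{2n-2}(\R)$ and nilradical $\mathfrak n$. Let $\mathrm D^x(X)$ be the largest semisimple quotient of $H_0(\mathfrak n,X)\otimes\delta_P^{-1/2}$ on which $\GL_1(\R)$ acts by $|\cdot|^x$.

\begin{cor}\label{cor:homology}
Let $m,n\geqslant1$. Let $X\in\HC_n^m$ be irreducible with infinitesimal character $(x,\lambda_2,\dots,\lambda_n)$, where $x>0$ and $x>|\lambda_i|$ for all $i$. Then
\[\TT_{m-1}\,\mathrm D^{-x}(X)\cong\Jac_{-x}\TT_m(X).\]
\end{cor}

This applies, with $x=\frac{m_1-1}2$, to each member of the unipotent packet above when $\epsilon_1=0$ and $m_1\geqslant3$ exceeds the other $m_i$. It identifies the operation of \cite[Corollary 1.3]{Hu25} with that of \cite[Corollary 1.6]{Hu25}, member by member.

\begin{eg}
The anti-tempered packet of $\Sp_8(F)$ attached to $S_5\oplus S_3\oplus S_1$ contains a supercuspidal representation. It is the image under $\TT_4$ of a unipotent representation of $\Sp_8(\R)$ containing the $\UU(4)$-type $\det^{-3}$.
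\end{eg}

\begin{rmk}
The functor is not faithful: it discards the $\sgn$-part of a parameter, and real packets are usually larger than their images. We treat neither orthogonal groups nor $p$-adic parameters that are not real. Like \cite{Hu25}, we rely on the local results of \cite{Ar13}.
\end{rmk}

\subsection{Existing results}

Functors of the shape \eqref{eq:T} originate with Arakawa--Suzuki \cite{AS98} and Etingof--Freund--Ma \cite{EFM09}. Their effect on standard and irreducible modules was studied for $\GL_n(\R)$ by Ciubotaru--Trapa \cite{CT12}, and for $\GL_n(\C)$ by Chan--Wong \cite{CW23}. For $\Sp_{2n}(\R)$, the summand $c=1$, $k=n$ is due to Ciubotaru--Trapa \cite{CT11}, who computed it on spherical representations. Calvert \cite{Ca19} treated the other minimal principal series. Lemmas \ref{lem:action} and \ref{lem:induction} below adapt the computations of these papers.

A second line of work compares spaces of Langlands parameters. Barchini--Trapa \cite{BT} embed $p$-adic orbit closures in real ones at integral infinitesimal character, and so relate multiplicities and microlocal packets. Microlocal packets are compared with Arthur's packets in \cite{AAM24} and \cite{CHL26}. Deng--Huang--Xu--Zhao \cite{DHXZ26} match labelled Arthur packets of $\UU(p,q)$ with those of $p$-adic classical groups, for $p$-adic parameters $\bigoplus S_{a_i}\boxtimes S_{b_i}$ with $a_i>b_i$. That condition excludes the anti-tempered parameters. These geometric comparisons give maps of sets or Grothendieck groups, not functors on representations.

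The principle that translation corresponds to the Jacquet functor is taken from \cite{CW23,Hu24,DHXZ26}. The main new step here is a twisted version of the functor of \cite{CT12}, whose sign we determine by an Archimedean root number.

\subsection{Organization}

Section \ref{sec:prelim} recalls endoscopic transfer and sets up the Hecke algebra actions. Section \ref{sec:reduction} reduces all the results above to Propositions \ref{prop:GL} and \ref{prop:K}. Section \ref{sec:twisted} proves the first, which concerns twisted characters of general linear groups. Section \ref{sec:types} proves the second, which concerns one-dimensional $K$-types.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}\label{ss:notation}

Normalized parabolic induction is written with $\times$ and $\rtimes$. Grothendieck groups have complex coefficients. For a real classical or general linear group, $\Cas$ is the Casimir operator, normalized to act by $\sum\lambda_i^2$ at infinitesimal character $\lambda$. Suppose $\Cas$ has the single eigenvalue $r$ on a module $X$ of a symplectic or even special orthogonal group with standard representation $V$. Then $E_xX$ is the generalized eigenspace of $\Cas$ in $X\otimes V$ for the eigenvalue $r+2x+1$. We extend $E_x$ additively.

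Given integers $\lambda_1>\dots>\lambda_r\geqslant0$ and signs $\epsilon_i$, let $\sigma(\lambda,\epsilon)$ be the discrete series of $\Sp_{2r}(\R)$ with Harish-Chandra parameter $(\epsilon_i\lambda_i)$. If $\lambda_r=0$, it is the limit of discrete series for the chamber selected by $\epsilon_r$. We use the Whittaker datum for which $\epsilon=(+,-,+,\dots)$ gives the generic representation; this choice is inherited by Levi subgroups. By \cite{Sh08}, the parameter and label of $\sigma(\lambda,\epsilon)$ are
\begin{equation}\label{eq:label}
R_{2\lambda_1+1}\oplus\dots\oplus R_{2\lambda_r+1}\oplus\sgn^r,\qquad \ve(R_{2\lambda_i+1})=(-1)^{i-1}\epsilon_i .
\end{equation}
Here $\sgn^r$ is a power of $\sgn$, and $\ve(R_1)$ means $\ve(1)\ve(\sgn)$. Over $F$, the labels of real parameters do not depend on the Whittaker datum.

\subsection{Endoscopic transfer}

Let $J$ be the antidiagonal $N\times N$ matrix with $J_{i,N+1-i}=(-1)^{i-1}$, and let $\tau(g)=Jg^{-\Tp}J^{-1}$. Then $J^2=(-1)^{N-1}$ and $\tau(J)=J$. Denote the standard and irreducible modules of $\GL_N$ by $I_\phi$ and $L_\phi$.

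If $\phi$ is self-dual, $I_\phi$ has an extension $I_\phi^+$ to $\GL_N\rtimes\langle\tau\rangle$ in which $\tau$ fixes the Whittaker functional \cite[Section 2.2]{Ar13}. This normalization is preserved by induction from $\tau$-stable standard parabolic subgroups. Let $L_\phi^+$ be the resulting extension of the quotient $L_\phi$. For an Arthur parameter $\psi$ with associated Langlands parameter $\phi_\psi$, put $\pi_\psi^+=L_{\phi_\psi}^+$. We use the same symbols for twisted characters. Let $\DD_N$, or $\DD_N(F)$ in the $p$-adic case, be the span of the $I_\phi^+$ with $\phi$ orthogonal of dimension $N$.

The part of $\DD_N$ with a given determinant is the twisted transfer of the stable characters of $\Sp_{N-1}$ if $N$ is odd. If $N$ is even, it is the transfer of the $\OO_N$-invariant stable characters of a quasi-split $\SO_N$. Let $N_1+N_2=2n+1$. When the two determinants agree, the product of the two classical groups is an endoscopic group of $\Sp_{2n}$. Endoscopic transfer therefore gives a map $\Tran$ from $\DD_{N_1}\otimes\DD_{N_2}$ to the Grothendieck group of $\Sp_{2n}$. We set it equal to zero when the determinants differ.

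\begin{fact}[{\cite[Theorem 2.2.1]{Ar13}}]\label{fact:Arthur}
Over either field, $\pi_\psi^+\in\DD_N$ for every orthogonal $\psi$ of dimension $N$. Let $\phi=\phi_1\oplus\phi_2$ and $\psi=\psi_1\oplus\psi_2$ be orthogonal decompositions of parameters of $\Sp_{2n}$, and let $s=(1,-1)$. Then
\begin{equation}\label{eq:Arthur}
\Tran(I_{\phi_1}^+\otimes I_{\phi_2}^+)=\sum_\ve\ve(s)I(\phi,\ve),\qquad
\Tran(\pi_{\psi_1}^+\otimes\pi_{\psi_2}^+)=\sum_\ve\ve(ss_\psi)\pi(\psi,\ve),
\end{equation}
where $s_\psi$ is the image of $-1$ in Arthur's $\SL_2(\C)$. Each $\pi(\psi,\ve)$ is semisimple.
\end{fact}

For a twisted character of $\GL_j(F)$, let $\Jac_x$ be the $|\cdot|^x\otimes(-)\otimes|\cdot|^{-x}$ part of its Jacquet module along $\GL_1\times\GL_{j-2}\times\GL_1$. It is zero if $j\leqslant1$.

\begin{fact}[{\cite{Hi04}, \cite[Section 6 and Appendix C]{Xu17}}]\label{fact:Jac}
Over $F$,
\[\Jac_x\Tran(\Pi_1\otimes\Pi_2)=\Tran(\Jac_x\Pi_1\otimes\Pi_2+\Pi_1\otimes\Jac_x\Pi_2).\]
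\end{fact}

Over $\R$, tensoring with $V$ preserves stability, so we can transport $E_x$ to $\DD_N$. Let $\GL_N$ act on $\End(\C^N)$ by conjugation, and let $\tau$ act by $Y\mapsto(-1)^{N-1}JY^\Tp J^{-1}$.

\begin{lem}\label{lem:translation}
\begin{enumerate}
\item $E_x\Tran(\Pi_1\otimes\Pi_2)=\Tran(E_x\Pi_1\otimes\Pi_2+\Pi_1\otimes E_x\Pi_2)$.
\item Suppose $\Cas$ acts on $\Pi\in\DD_N$ by $r$. Then $E_x\Pi$ is the component with eigenvalue $r+4x+2$ of $\Pi\otimes\End(\C^N)$ if $N$ is even, and of $\Pi\otimes\End(\C^N)-\Pi$ if $N$ is odd.
\end{enumerate}
\end{lem}
\begin{pf}
At a strongly regular element, the transfer of a stable character is a weighted sum of its values at the matching elements. So transfer commutes with multiplication by class functions that agree on matching elements.

If $(h_1,h_2)$ matches $g\in\Sp_{2n}(\R)$, then the eigenvalues of $g$ are those of $h_1$ together with those of $h_2$. Hence the character of $V$ corresponds to the sum of the characters of the two standard representations.

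A strongly regular twisted element is conjugate over $\C$ to $\diag(t_1,\dots,t_N)\tau$. Its norms have eigenvalues $(t_i/t_{N+1-i})^{\pm1}$, $i\leqslant N/2$, on the standard representation \cite[Section 3]{KS99}. The operator $\tau$ sends the matrix unit $e_{il}$ to $(-1)^{N-1+i+l}e_{N+1-l,N+1-i}$. So the twisted character of $\End(\C^N)$ equals $\sum_{i=1}^Nt_i/t_{N+1-i}$. This is the standard character at the norm, plus $1$ if $N$ is odd.

It remains to take components. Eigenvalues of $\Cas$ add under ordinary transfer and double under twisted transfer.
\end{pf}

\subsection{Graded Hecke algebras}

The algebra $\HH_k(c)$ is generated by the Weyl group $\langle s_1,\dots,s_{k-1},t\rangle$ of type $C_k$ and commuting elements $y_1,\dots,y_k$, subject to
\[s_iy_i-y_{i+1}s_i=1,\qquad ty_k+y_kt=2c .\]
In addition $s_i$ commutes with $y_l$ for $l\neq i,i+1$, and $t$ commutes with $y_l$ for $l<k$. Replacing $t$ by $-t$ identifies $\HH_k(c)$ with $\HH_k(-c)$. The subalgebra generated by the $s_i$ and $y_i$ is denoted by $\HH_k$. It has the involution $\tau(s_i)=s_{k-i}$, $\tau(y_i)=-y_{k+1-i}$. Modules are finite-dimensional, and their weights, that is, the joint generalized eigenvalues of the $y_i$, are assumed real.

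\begin{fact}\label{fact:Hecke}
\begin{enumerate}
\item For odd $c$, let $\sigma_c$ be the representation of $\Sp_{c^2-1}(F)$ with parameter $S_{2|c|-1}\oplus\dots\oplus S_3\oplus S_1$ and the unique alternating label. It is supercuspidal, and $|\cdot|^x\rtimes\sigma_c$ reduces at $x=\pm c$. The irreducible objects of $\mathcal R_m$ are the representations with cuspidal support $(|\cdot|^{x_1},\dots,|\cdot|^{x_k};\sigma_c)$, where $x_i\in\R$ and $c^2+2k=2m+1$ \cite{Mo11,Xu17}.

\item The part of $\mathcal R_m$ belonging to $\sigma_c$ is equivalent to the category of $\HH_k(c)$-modules \cite{Lu89,So22}. We normalize the equivalence so that restriction to a parabolic subalgebra is the Jacquet functor of the opposite parabolic subgroup. Then tensor induction is parabolic induction, and the weight $(x_1,\dots,x_k)$ occurs in $\pi$ with multiplicity
\begin{equation}\label{eq:weight-p}
[\Jac_{-x_k}\cdots\Jac_{-x_1}\pi:\sigma_c].
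\end{equation}

\item In the same way, $\HH_j$-modules are the finite length representations of $\GL_j(F)$ with real parameters \cite{Bo76,Lu89}. Steinberg representations correspond to the sign character. This equivalence and its compatibility with Jacquet functors are equivariant for $\tau$. In particular, on twisted characters $\Jac_{-x}$ is the passage to the generalized eigenspace $y_1=x$, $y_j=-x$.

\item For $c\neq0$, a virtual $\HH_k(c)$-module is determined by its weight multiplicities \cite[Theorem 5.5]{EM97}.
\end{enumerate}
\end{fact}

The reason for (4) is short. By the Langlands classification and induction on the rank, a relation among weight multiplicities involves only tempered modules. The involution $y_i\mapsto-y_i$, $w\mapsto\sgn(w)w$ then shows that it involves only modules with weight zero. There is just one such simple module, because no parameter of the algebra vanishes.

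Since the integers $c\equiv1\pmod4$ represent the odd integers up to sign, $\mathcal R_m$ is the direct sum of the module categories of $\HH_k(c)$ over the index set in \eqref{eq:T}.

\subsection{The Hecke algebra action}

For $G=\Sp_{2n}(\R)$, put $N=2n+1$, $K=\UU(n)$ and $V=\C^{2n}=V_+\oplus V_-$. Here $V_+$ is the standard representation of $K$, and $V_-$ is its dual. Let $\xi$ act on $V_\pm$ by $\pm1$. For $G=\GL_N(\R)$, put $K=\OO(N)$ and $V=\C^N$. In the two cases define, with $c$ odd,
\[T_{c,k}(X)=\Hom_K(\det^c,X\otimes V^{\otimes k}),\qquad T_k(\Pi)=\Hom_K(\det,\Pi\otimes V^{\otimes k}).\]
These functors are exact, and are zero for $k<0$.

Number the tensor factors from $0$ to $k$. Let $\Omega=\Omega^{\mathfrak k}+\Omega^{\mathfrak p}$ be the Casimir tensor, split according to $\mathfrak g=\mathfrak k\oplus\mathfrak p$. It is formed with $\frac12\mathrm{tr}_V$ in the first case and $\mathrm{tr}_V$ in the second. Let $\Cas_i$ be the Casimir operator of the factors $0,\dots,i$, and let $P_{il}$ interchange two factors. Put
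\begin{equation}\label{eq:y}
y_i=\tfrac12(\Cas_i-\Cas_{i-1}-1)=\sum_{0\leqslant l<i}\Omega_{li}+\tfrac{N-1}2,\qquad s_i=-P_{i,i+1},\qquad t=\xi_k .
\end{equation}

\begin{lem}\label{lem:action}
These operators make $T_k(\Pi)$ an $\HH_k$-module. If $T_{c,k-2}(X)=0$, they make $T_{c,k}(X)$ an $\HH_k(c)$-module, in which $(x_1,\dots,x_k)$ has multiplicity
\begin{equation}\label{eq:weight-R}
[E_{x_k}\cdots E_{x_1}X:\det^c].
\end{equation}
\end{lem}
\begin{pf}
The operators commute with $K$, the $y_i$ commute with each other, and \eqref{eq:weight-R} is clear from \eqref{eq:y}. Only two relations need checking.

On $V\otimes V$, $\Omega$ is the flip for $\GL_N$. For $\Sp_{2n}$ it differs from the flip by an operator factoring through the trivial representation. That operator induces zero on $T_{c,k}(X)$, as it factors through $T_{c,k-2}(X)$. Hence $y_{i+1}=s_iy_is_i+\Omega_{i,i+1}=s_iy_is_i-s_i$.

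Conjugation by $\xi$ is the Cartan involution, so
\[\xi_ky_k+y_k\xi_k=2\xi_k\Big(\sum_{l<k}\Omega^{\mathfrak k}_{lk}+n\Big).\]
The Casimir operator of $\mathfrak k=\mathfrak{gl}_n$ acts on $V$ by $n$. The bracket is therefore $\sum_a(Z^a)_kZ_a$, where $Z_a$, $Z^a$ are dual bases of $\mathfrak k$ and $Z_a$ acts diagonally on all factors. On vectors of type $\det^c$ this equals $c\,\xi_k$. Thus $ty_k+y_kt=2c$.
\end{pf}

The weights are real when the infinitesimal characters are real, since tensoring with $V$ shifts them by weights of $V$.

\subsection{Parabolic induction}

\begin{lem}\label{lem:induction}
Let $\Pi$ and $X$ be Harish-Chandra modules of $\GL_r(\R)$ and $\Sp_{2(n-r)}(\R)$. Suppose $T_i(\Pi)=0$ for $i<a$, and $T_{c,i}(X)=0$ for $i<b$. Then $T_{c,i}(\Pi\rtimes X)=0$ for $i<a+b$. If $a,b\geqslant0$, then
\[T_{c,a+b}(\Pi\rtimes X)\cong\HH_{a+b}(c)\otimes_{\HH_a\otimes\HH_b(c)}\big(T_a(\Pi)\otimes T_{c,b}(X)\big).\]
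\end{lem}
\begin{pf}
Let $P$ be the parabolic subgroup and $M$ its Levi component. Write $V|_M=V_1\oplus V'\oplus V_1^*$, where $P$ stabilizes $V_1$ and $V_1\oplus V'$. We have $K\cap M=\OO(r)\times\UU(n-r)$, and $\det^c$ restricts to $\det$ on $\OO(r)$. Frobenius reciprocity gives
\[T_{c,i}(\Pi\rtimes X)=\Hom_{K\cap M}(\det^c,\Pi\otimes X\otimes V^{\otimes i}).\]
This is a direct sum over words of length $i$ in the letters $V_1,V',V_1^*$. A word in which $V'$ occurs $b'$ times contributes $T_{i-b'}(\Pi)\otimes T_{c,b'}(X)$. The vanishing follows.

Let $i=a+b$, so that only words with $b'=b$ contribute. The operator $\xi$ preserves $V'$ and interchanges $V_1$ with $V_1^*$. Hence, as a representation of the Weyl group, the whole space is induced from the summand $U$ of the word $V_1^a(V')^b$.

It remains to compute the $y_l$ on $U$. Order the letters by $V_1<V'<V_1^*$, and filter $\Pi\otimes X\otimes V^{\otimes l}$ lexicographically. The steps are $P$-submodules, and the unipotent radical acts trivially on the graded pieces. So $\Cas_l$ preserves the induced filtration of $(\Pi\rtimes X)\otimes V^{\otimes l}$, and acts on its graded pieces by inducing the Casimir operator of $M$. Consequently $\Cas_l$ also preserves the finer lexicographic filtration of $(\Pi\rtimes X)\otimes V^{\otimes i}$.

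The first word with a non-zero contribution is $V_1^a(V')^b$. Thus $U$ is stable under all $y_l$, and they act on it through the operators \eqref{eq:y} of the two factors of $M$. The resulting map from the induced module is bijective by the previous paragraph.
\end{pf}

\subsection{Level}

\begin{lem}\label{lem:level}
\begin{enumerate}
\item Let $\phi$ be a parameter of $\GL_N(\R)$ of level $j$. Then $T_i(I_\phi)=0$ for $i<j$. Moreover $T_j(I_\phi)\cong I_{\phi^\flat}$ and $T_j(L_\phi)\cong L_{\phi^\flat}$.
\item For $\GL_N(\R)$ and for $\Sp_{2n}(\R)$, every irreducible factor of a standard module of level $j$ has level at least $j$.
\end{enumerate}
\end{lem}
\begin{pf}
(1) The statements on $I_\phi$ are \cite[Theorem 3.5 and Remark 3.6]{CT12}, and hold for any order of the inducing factors. So $T_j(L_\phi)$ is a quotient of $I_{\phi^\flat}$ that embeds in the module induced in the opposite order. It is therefore $L_{\phi^\flat}$ or zero.

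Suppose $\phi$ has two-dimensional summands $R_{a_i}|\cdot|^{x_i}$, and $r$ summands of the form $|\cdot|^x$. The lowest $\OO(N)$-type of $L_\phi$ is $\det$ times the representation attached to the partition $(a_1,a_2,\dots,1^r)$ of $j$; see \cite{Vo86}. The latter occurs in $V^{\otimes j}$, so $T_j(L_\phi)\neq0$.

(2) For $\GL_N$ this follows from (1) and exactness. For $\Sp_{2n}$, suppose $L(\phi',\ve')$ occurs in $I(\phi,\ve)$. By the geometric form of the Kazhdan--Lusztig--Vogan theorem \cite[Corollary 15.13]{ABV92}, the orbit of $\phi$ lies in the closure of the orbit of $\phi'$. The same then holds in the parameter space of $\GL_{2n+1}(\R)$. There all local systems are trivial, so the same theorem shows that $L_{\phi'}$ occurs in $I_\phi$.
\end{pf}

\section{Reduction}\label{sec:reduction}

The plan is to compare the weight multiplicities \eqref{eq:weight-p} and \eqref{eq:weight-R}. On endoscopic characters, both $E_x$ and $\Jac_{-x}$ can be computed on general linear groups. What is left at the end is a comparison of the $K$-type $\det^c$ with the supercuspidal representation $\sigma_c$.

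\subsection{Two propositions}

For an integer $j$, let $\DD_N^j\subseteq\DD_N$ be spanned by the $I_\phi^+$ with $\ell(\phi)\geqslant j$. Define $\flat_j:\DD_N^j\to\DD_j(F)$ by sending $I_\phi^+$ to $I_{\phi^\flat}^+$ if $\ell(\phi)=j$, and to zero otherwise.

\begin{prop}\label{prop:GL}
\begin{enumerate}
\item If $\psi$ is orthogonal of dimension $N$ and level $j$, then $\pi_\psi^+\in\DD_N^j$ and $\flat_j\pi_\psi^+=\pi_{\psi^\flat}^+$.
\item $E_x\DD_N^j\subseteq\DD_N^{j-2}$, and $\flat_{j-2}E_x=\Jac_{-x}\flat_j$ on $\DD_N^j$.
\end{enumerate}
\end{prop}

\begin{prop}\label{prop:K}
Let $c\equiv1\pmod4$, and let $I(\phi,\ve)$ be a standard module of $\Sp_{2n}(\R)$.
\begin{enumerate}
\item $T_{c,i}(I(\phi,\ve))=0$ whenever $c^2+2i<\ell(\phi)$.
\item If $\ell(\phi)=c^2$, then $[I(\phi,\ve):\det^c]=[I(\phi^\flat,\ve^\flat):\sigma_c]$.
\end{enumerate}
\end{prop}

They are proved in Sections \ref{sec:twisted} and \ref{sec:types}, and we assume them for the rest of this section.

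Let $X\in\HC_n^m$ and $c^2+2k=2m+1$. By Proposition \ref{prop:K}(1), $T_{c,i}(X)=0$ for $i<k$. So Lemma \ref{lem:action} and Fact \ref{fact:Hecke} turn \eqref{eq:T} into an exact functor $\TT_m:\HC_n^m\to\mathcal R_m$. By Lemma \ref{lem:level}(2), $\HC_n^m$ contains the standard modules of level at least $2m+1$, and they span its Grothendieck group. Those of level greater than $2m+1$ are killed by $\TT_m$.

\subsection{Compatibility with endoscopic transfer}

\begin{thm}\label{thm:transfer}
Let $N_1+N_2=2n+1$ and $j_1+j_2=2m+1$. For $\Pi_1\in\DD_{N_1}^{j_1}$ and $\Pi_2\in\DD_{N_2}^{j_2}$,
\[\TT_m\Tran(\Pi_1\otimes\Pi_2)=\Tran(\flat_{j_1}\Pi_1\otimes\flat_{j_2}\Pi_2)\]
in the Grothendieck group of $\mathcal R_m$.
\end{thm}
\begin{pf}
Fix $c\equiv1\pmod4$. By Fact \ref{fact:Hecke}(4), it is enough to prove that
\begin{equation}\label{eq:weights}
[E_{x_k}\cdots E_{x_1}\Tran(\Pi_1\otimes\Pi_2):\det^c]
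=[\Jac_{-x_k}\cdots\Jac_{-x_1}\Tran(\flat_{j_1}\Pi_1\otimes\flat_{j_2}\Pi_2):\sigma_c]
\end{equation}
for all integers $j_1,j_2$ with $j_1+j_2=c^2+2k$. We use induction on $k$.

Let $k=0$. We may take $\Pi_i=I_{\phi_i}^+$. If $\ell(\phi_i)>j_i$ for some $i$, the right side vanishes by definition and the left side by Proposition \ref{prop:K}(1). Otherwise $\phi=\phi_1\oplus\phi_2$ has level $c^2$. The labels of $\phi^\flat$ are exactly the $\ve^\flat$, and $\ve^\flat$ takes the value $\ve(s)$ on the element attached to $\phi_1^\flat\oplus\phi_2^\flat$. So \eqref{eq:weights} follows from \eqref{eq:Arthur} and Proposition \ref{prop:K}(2).

Let $k>0$ and $x=x_1$. By Lemma \ref{lem:translation}(1),
\[E_x\Tran(\Pi_1\otimes\Pi_2)=\Tran(E_x\Pi_1\otimes\Pi_2)+\Tran(\Pi_1\otimes E_x\Pi_2).\]
By Proposition \ref{prop:GL}(2), the induction hypothesis applies to these terms, with $(j_1-2,j_2)$ and $(j_1,j_2-2)$ respectively. Their $p$-adic counterparts add up to
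\[\Tran(\Jac_{-x}\flat_{j_1}\Pi_1\otimes\flat_{j_2}\Pi_2)+\Tran(\flat_{j_1}\Pi_1\otimes\Jac_{-x}\flat_{j_2}\Pi_2).\]
By Fact \ref{fact:Jac}, this is $\Jac_{-x}\Tran(\flat_{j_1}\Pi_1\otimes\flat_{j_2}\Pi_2)$.
\end{pf}

\subsection{Proof of the main results}

\begin{pf}[ of Theorem \ref{thm:main}]
\emph{Arthur packets, in the Grothendieck group.} Every $s\in A_\psi$ comes from an orthogonal decomposition $\psi=\psi_1\oplus\psi_2$. By Proposition \ref{prop:GL}(1), $\Tran(\pi_{\psi_1}^+\otimes\pi_{\psi_2}^+)$ is a combination of standard modules of level at least $2m+1$. Fourier inversion in \eqref{eq:Arthur} shows that the same holds for $\pi(\psi,\ve)$, which therefore lies in $\HC_n^m$.

The natural surjection $A_\psi\to A_{\psi^\flat}$ sends $s$ to the element attached to $\psi_1^\flat\oplus\psi_2^\flat$, and sends $s_\psi$ to $s_{\psi^\flat}$. So Theorem \ref{thm:transfer} and Proposition \ref{prop:GL}(1) give
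\[\sum_\ve\ve(ss_\psi)\,\TT_m\pi(\psi,\ve)=\sum_\ve\ve(ss_\psi)\,\pi(\psi^\flat,\ve^\flat)\qquad\text{for all }s\in A_\psi .\]
Hence $\TT_m\pi(\psi,\ve)$ and $\pi(\psi^\flat,\ve^\flat)$ have the same irreducible factors. For tempered $\psi$ the latter is irreducible or zero. This proves (2) for tempered parameters, in all ranks and levels.

\emph{Standard modules.} Write $I(\phi,\ve)=\Delta_1\times\dots\times\Delta_r\rtimes\pi_0$. Here $\pi_0$ is tempered, and the $\Delta_i$ are relative discrete series of $\GL_1(\R)$ or $\GL_2(\R)$ with decreasing positive exponents. By Lemma \ref{lem:level}(1), a factor $\Delta_i$ of level $a>0$ has as image the twisted Steinberg representation $\Delta_i^\flat$ of $\GL_a(F)$ with the same exponent. A factor of level zero has as image the trivial representation of $\GL_0(F)$. Lemma \ref{lem:induction} and the tempered case now give $\TT_mI(\phi,\ve)\cong I(\phi^\flat,\ve^\flat)$. A block in which $c^2$ exceeds the level of $\pi_0$ contributes to neither side.

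\emph{Irreducible modules.} The same computation applies to $\Delta_1^\vee\times\dots\times\Delta_r^\vee\rtimes\pi_0$, which contains $L(\phi,\ve)$. So $\TT_mL(\phi,\ve)$ is the image of a map from $I(\phi^\flat,\ve^\flat)$ to its oppositely induced module. It is therefore $L(\phi^\flat,\ve^\flat)$ or zero.

Suppose $L(\phi^\flat,\ve^\flat)\neq0$. By exactness it occurs in $\TT_mL(\phi',\ve')$ for some factor $L(\phi',\ve')$ of $I(\phi,\ve)$. Then $\phi'$ has level $2m+1$, and $(\phi'^\flat,\ve'^\flat)=(\phi^\flat,\ve^\flat)$ by the previous paragraph. Now $\phi^\flat$ determines all summands of $\phi$ other than the $\sgn|\cdot|^x$, and the infinitesimal character determines the rest. So $(\phi',\ve')=(\phi,\ve)$, and (2) is proved.

By (2), $\TT_m$ preserves semisimplicity. Together with the first step, this proves (1).

For (3), the Grothendieck group of $\HC_n^m$ is spanned by transfers as in Theorem \ref{thm:transfer}. So $E_x$ maps $\HC_n^m$ to $\HC_n^{m-1}$, by Lemma \ref{lem:translation}(1) and Proposition \ref{prop:GL}(2). The two representations in (3) have the same weights, by \eqref{eq:weight-p} and \eqref{eq:weight-R}.
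\end{pf}

\begin{pf}[ of Corollary \ref{cor:lift}]
The operation $\sharp$ preserves dimension, orthogonality and infinitesimal character, and $\flat$ is its left inverse. Hence $\TT_n\pi^\sharp=\pi$. As seen above, $\pi^\sharp$ is the only irreducible object of $\HC_n^n$ with this infinitesimal character and this image. The multiplicity formulas follow from Theorem \ref{thm:main} by exactness.
\end{pf}

\begin{pf}[ of Corollary \ref{cor:homology}]
Let $X=L(\phi,\ve)$. By Frobenius reciprocity, an irreducible $X'=L(\phi',\ve')$ occurs in $\mathrm D^{-x}(X)$ with multiplicity $\dim\Hom(X,|\cdot|^{-x}\rtimes X')$. If this is non-zero, $X'$ has infinitesimal character $(\lambda_2,\dots,\lambda_n)$, so its Langlands exponents are less than $x$. For any such $X'$, the module $|\cdot|^{-x}\rtimes X'$ has the irreducible socle $L(|\cdot|^x\oplus\phi'\oplus|\cdot|^{-x},\ve')$. Thus $\mathrm D^{-x}(X)=L(\phi',\ve)$ if $\phi=|\cdot|^x\oplus\phi'\oplus|\cdot|^{-x}$, and $\mathrm D^{-x}(X)=0$ if $|\cdot|^x$ is not a summand of $\phi$.

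The exponents of $|\cdot|^u\boxtimes S_a$ lie between the two coordinates of $R_a|\cdot|^u$. So $x$ bounds the infinitesimal character of $\phi^\flat$ and occurs in it at most once. The same argument therefore applies over $F$, where the geometric lemma gives $\Jac_{-x}(|\cdot|^{-x}\rtimes\pi')=\pi'$. It shows that $\Jac_{-x}$ removes $|\cdot|^{\pm x}\boxtimes S_1$ from $\phi^\flat$ if these are summands, and gives zero otherwise. Now apply Theorem \ref{thm:main}(2).
\end{pf}

\section{Twisted characters of general linear groups}\label{sec:twisted}

This section proves Proposition \ref{prop:GL}. We realize $\flat_j$ by the functor $T_j$. Throughout, $V=\C^N$ and $K=\OO(N)$.

\subsection{The twisted functor}

Let $\Pi$ be a Harish-Chandra module of $\GL_N(\R)\rtimes\langle\tau\rangle$ whose irreducible factors have level at least $j\geqslant0$. Put $\vartheta=J^{-1}\tau$. It acts on $\GL_N(\R)$ by $g\mapsto g^{-\Tp}$, so it commutes with $K$ and acts by $-1$ on $\mathfrak p$. Its square is the scalar matrix $(-1)^{N-1}$. Let $w_0$ reverse the factors of $V^{\otimes j}$. On $T_j(\Pi)$, define
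\begin{equation}\label{eq:twist}
\tau_j=\kappa\cdot(\sqrt{-1})^{\,j(N-1)}\,\Pi(\vartheta)\otimes w_0 .
\end{equation}
The sign $\kappa$ will be chosen below, and depends only on $N$ and the parity of $j$.

\begin{lem}\label{lem:twist}
The operator $\tau_j$ extends $T_j(\Pi)$ to a module over $\HH_j\rtimes\langle\tau\rangle$.
\end{lem}
\begin{pf}
Only the part of $\Pi$ on which $-1\in K$ acts by $(-1)^{N+j}$ contributes to $T_j(\Pi)$. Hence $\tau_j^2=1$. Clearly $\tau_js_i\tau_j=s_{j-i}$.

On $V\otimes V$, $\Omega^{\mathfrak k}$ is half the flip minus an operator factoring through the trivial $K$-type. The latter induces zero, because $T_{j-2}(\Pi)=0$. The Casimir operator of $\mathfrak k$ acts on $V$ by $\frac{N-1}2$, and $\mathfrak k$ kills vectors of type $\det$. So on $T_j(\Pi)$,
\[\Omega_{0i}^{\mathfrak k}+\tfrac12\sum_{l\geqslant1,\ l\neq i}P_{li}+\tfrac{N-1}2=0,
\qquad\text{hence}\qquad
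y_i=\Omega_{0i}^{\mathfrak p}+\tfrac12\sum_{1\leqslant l<i}P_{li}-\tfrac12\sum_{l>i}P_{li}.\]
It follows that $\tau_jy_i\tau_j=-y_{j+1-i}$.
\end{pf}

By exactness and Fact \ref{fact:Hecke}(3), $T_j$ now maps twisted characters of level at least $j$ to twisted characters of $\GL_j(F)$.

\subsection{Whittaker normalization}

We need the Archimedean newform theory of Humphries. Use the additive character $x\mapsto e^{2\pi\sqrt{-1}x}$. Let $\Psi(s,W,W')$ be the Rankin--Selberg integral for $\GL_N\times\GL_{N-1}$. Let $w$ be the antidiagonal permutation matrix, and put $\widetilde W(g)=W(wg^{-\Tp})$.

\begin{fact}\label{fact:newform}
Let $N\geqslant2$, and let $\Pi'$ be an irreducible tempered representation of $\GL_N(\R)$. Let $j$ be the least degree in which the $\OO(N)$-type of spherical harmonics occurs in $\Pi'$. Let $W$ be the Whittaker function of a non-zero $\OO(N-1)$-fixed vector of this type. Let $W'$ be the spherical Whittaker function of $\pi'=1\times\dots\times1$ on $\GL_{N-1}(\R)$, for the inverse character.
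\begin{enumerate}
\item $\Psi(s,W,W')$ is a non-zero constant multiple of $L(s,\Pi'\times\pi')$ \cite[Section 4]{Hum25}.
\item Up to a sign that depends only on $N$ and the central characters \cite[Theorem 2.1]{Ja09},
\[\frac{\Psi(1-s,\widetilde W,\widetilde W')}{L(1-s,\Pi'^\vee\times\pi'^\vee)}=\ve(s,\Pi'\times\pi')\,\frac{\Psi(s,W,W')}{L(s,\Pi'\times\pi')} .\]
\end{enumerate}
\end{fact}

\begin{lem}\label{lem:sign}
The signs $\kappa$ can be chosen so that $T_j(I_\phi^+)\cong I_{\phi^\flat}^+$ for every self-dual $\phi$ of dimension $N$ and level $j$.
\end{lem}
\begin{pf}
Both sides extend $I_{\phi^\flat}$, by Lemma \ref{lem:level}(1). Since $I_{\phi^\flat}$ has only scalar endomorphisms, the two extensions differ at most by a sign. The sign character of the symmetric group occurs in $I_{\phi^\flat}$ exactly once. We compare the two actions of $\tau$ on that line.

\emph{The $p$-adic side.} The unique generic factor of $I_{\phi^\flat}$ is itself a standard module \cite{Ze80}, so it contains the line. By exactness of the Whittaker functor, it inherits its Whittaker normalized extension. The same holds for the standard principal series with the same cuspidal support, so it suffices to treat that principal series. It is $\HH_j\otimes_{\C[y_1,\dots,y_j]}\C_\nu$, with $\tau$ fixing $1\otimes1$. The line is spanned by $\sum_v\sgn(v)v\otimes1$, summed over the symmetric group, and $\tau$ acts on it by $+1$.

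\emph{The real side.} The restriction of $I_\phi^+$ to $K\rtimes\langle\tau\rangle$ does not depend on the exponents of $\phi$. We may set them to zero, so that $\Pi=I_\phi$ is irreducible and tempered. If $N=1$ there is only one such $\phi$ for each parity of $j$, so let $N\geqslant2$.

Put $\Pi'=\Pi\otimes\sgn\circ\det$. Since $\det J=1$, this twist does not change the operator $\vartheta$. As $s_i=-P_{i,i+1}$, the line consists of symmetric tensors, on which $w_0$ is trivial. Since $T_i(\Pi)=0$ for $i<j$, spherical harmonics of degree less than $j$ do not occur in $\Pi'$. The line is thus the multiplicity space in $\Pi'$ of the spherical harmonics of degree $j$. Let $\vartheta$ act on this $K$-type by the scalar $u$, and take $W$, $W'$ as in Fact \ref{fact:newform}.

In the Whittaker normalization, $\tau$ acts on Whittaker functions by $W\mapsto W\circ\tau$. Hence
\[uW(g)=W(\tau(gJ^{-1}))=W(Jg^{-\Tp}J^{-2}).\]
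Write $J=wd$, where $d=\diag(d',1)$ is diagonal with alternating entries $\pm1$. Then $\widetilde W(dg)=\pm uW(g)$, where the sign is the value of the central character at $J^2$. The function $g\mapsto\widetilde W'(d'g)$ is a spherical Whittaker function of $\pi'$ for the same character as $W'$. So it equals $u'W'$, for a non-zero constant $u'$ depending only on $N$. Substituting $d'g$ for $g$ in the integral, we get
\[\Psi(1-s,\widetilde W,\widetilde W')=\pm uu'\,\Psi(1-s,W,W').\]

The root numbers of $1$, $\sgn$ and $R_a$ are $1$, $\sqrt{-1}$ and $(\sqrt{-1})^a$. Therefore $\ve(s,\Pi'\times\pi')=(\sqrt{-1})^{\,j(N-1)}$. Both representations are self-dual, so Fact \ref{fact:newform} gives
\[uu'=\pm(\sqrt{-1})^{\,j(N-1)}.\]
The sign here depends only on $N$ and the central character of $\Pi'$, whose value at $-1$ is $(-1)^j$. Thus $(\sqrt{-1})^{\,j(N-1)}u$ depends only on $N$ and the parity of $j$. It is $\pm1$, since $\tau_j^2=1$. Taking it as $\kappa$ makes $\tau_j$ act on the line by $+1$.
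\end{pf}

Consequently $T_j=\flat_j$ on $\DD_N^j$.

\subsection{Translation and Jacquet functors}

\begin{pf}[ of Proposition \ref{prop:GL}]
By Lemma \ref{lem:level}(2) and unitriangularity, the twisted characters $I_\phi^+$ and the twisted characters $L_\phi^+$ have the same span, as $\phi$ runs over the self-dual parameters of level at least $j$. So an element of $\DD_N$ lies in $\DD_N^j$ exactly when its irreducible terms have level at least $j$.

(1) We have $(\phi_\psi)^\flat=\phi_{\psi^\flat}$, so $\pi_\psi^+\in\DD_N^j$. By Lemmas \ref{lem:level}(1) and \ref{lem:sign}, $T_j(\pi_\psi^+)$ is the irreducible quotient of $I_{\phi_{\psi^\flat}}^+$. This is $\pi_{\psi^\flat}^+$.

(2) Both claims are trivial for $j\leqslant1$, so let $j\geqslant2$. Take $\Pi=I_\phi^+$ with $\ell(\phi)\geqslant j$, and let $\Cas$ act on it by $r$. Put $\Pi_1=\Pi\otimes\End(V)=\Pi\otimes V\otimes V^*$. As $K$-modules $V^*=V$, so $T_i(\Pi_1)=T_{i+2}(\Pi)$ as vector spaces. This vanishes for $i<j-2$. By Lemma \ref{lem:level}(1), all factors of $\Pi_1$ have level at least $j-2$. Lemma \ref{lem:translation}(2) now gives $E_x\Pi\in\DD_N^{j-2}$.

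Identify $T_{j-2}(\Pi_1)$ with $T_j(\Pi)$ by putting $V$ in position $1$, $V^*$ in position $j$, and the other factors in between. The element $\vartheta$ acts on $V\otimes V^*$ as $(-1)^{N-1}$ times the flip. This sign cancels the change in the power of $\sqrt{-1}$ in \eqref{eq:twist}. So $\tau_{j-2}$ is identified with $\tau_j$.

Write $*$ for the factor $V^*$. On $V\otimes V^*$, $\Omega$ factors through the trivial representation. Since $T_{j-2}(\Pi)=0$, the operators $\Omega_{l*}$ with $l\geqslant1$ induce zero. By \eqref{eq:y}, the generators $y_i$, $s_i$ of $\HH_{j-2}$ therefore act as $y_{i+1}$, $s_{i+1}$.

Next we compute the Casimir operator of $\Pi_1$. The module $V^*$ is $V$ twisted by the Cartan involution, so $\Omega_{0*}=\Omega_{0j}^{\mathfrak k}-\Omega_{0j}^{\mathfrak p}=\tau_j\Omega_{01}\tau_j$. Hence
\[\Omega_{0*}+\Omega_{1*}+\tfrac{N-1}2=\tau_jy_1\tau_j=-y_j .\]
Thus the Casimir operator of $\Pi_1$ acts on $T_j(\Pi)$ by
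\[r+(2y_1+1)+(-2y_j+1).\]
Its generalized eigenspace for $r+4x+2$ is the sum, over $z\in\R$, of the joint generalized eigenspaces $(y_1,y_j)=(x+z,-x+z)$. The involution $\tau_j$ interchanges the summands indexed by $z$ and $-z$. So only $z=0$ contributes to the twisted character, and by Fact \ref{fact:Hecke}(3) its contribution is $\Jac_{-x}T_j(\Pi)$.

Finally, the extra term $-\Pi$ in Lemma \ref{lem:translation}(2) is killed by $T_{j-2}$. We conclude that $T_{j-2}(E_x\Pi)=\Jac_{-x}T_j(\Pi)$.
\end{pf}

\section{One-dimensional $K$-types}\label{sec:types}

This section proves Proposition \ref{prop:K}. Fix $c\equiv1\pmod4$, and let $\epsilon_c$ be its sign.

\subsection{Discrete series}

\begin{lem}\label{lem:DS}
Let $\sigma=\sigma(\lambda,\epsilon)$ be a discrete series of $\Sp_{2r}(\R)$ with parameter $\phi_0$.
\begin{enumerate}
\item If $T_{c,i}(\sigma)\neq0$, then $c^2+2i\geqslant\ell(\phi_0)$.
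\item Suppose $\ell(\phi_0)=c^2$. Then $\sigma$ contains $\det^c$ if and only if $r=|c|-1$, $\lambda=(r,\dots,1)$ and every $\epsilon_i$ equals $\epsilon_c$. In that case the multiplicity is one.
\end{enumerate}
\end{lem}
\begin{pf}
Let $p$ and $q$ count the positive and negative $\epsilon_i$, and put $d=p-q$. Put $e=1$ if $r$ is even and $e=0$ otherwise. By \eqref{eq:label},
\[\ell(\phi_0)=2\sum\lambda_i+r+e .\]

Reorder the coordinates so that the Harish-Chandra parameter $\mu$ is $K$-dominant, and view $\epsilon$ as the vector of its signs. Every $K$-type of $\sigma$ has highest weight $\Lambda=\mu+\rho_n-\rho_c+\beta$, where $\beta$ is a sum of $\mu$-positive roots \cite[Theorem 9.20]{Kn86}. Here $\rho_n$ and $\rho_c$ are the half sums of the non-compact and compact positive roots. Every $\mu$-positive root pairs non-negatively with $\epsilon$. Counting the roots which pair with it to $2$, we find
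\[\langle\rho_n-\rho_c,\epsilon\rangle=\binom{p+1}2+\binom{q+1}2-pq=\frac{d^2+r}2 .\]

If $T_{c,i}(\sigma)\neq0$, then $(c,\dots,c)-\Lambda$ is a weight of $V^{\otimes i}$ for some such $\Lambda$. Its coordinates have absolute values summing to at most $i$. Pairing with $\epsilon$ gives
\begin{equation}\label{eq:ineq}
2i\ \geqslant\ 2\sum\lambda_i+d^2+r-2cd\ =\ \ell(\phi_0)-c^2+\big((d-c)^2-e\big).
\end{equation}
If $r$ is even then $d-c$ is odd. So the last bracket is always non-negative, and (1) follows.

Suppose $i=0$ and $\ell(\phi_0)=c^2$. Then \eqref{eq:ineq} forces $|d-c|\leqslant1$, so $r\geqslant|d|\geqslant|c|-1$. On the other hand the $\lambda_i$ are distinct positive integers, so $c^2=\ell(\phi_0)\geqslant r^2+2r+e$. Hence $r=|c|-1$, $d=\epsilon_cr$ and $\lambda=(r,\dots,1)$. Conversely, this discrete series has lowest $K$-type $\det^c$, which occurs once.
\end{pf}

\subsection{Standard modules}

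\begin{pf}[ of Proposition \ref{prop:K}]
Write $\phi=\bigoplus_l(\phi_l\oplus\phi_l^\vee)\oplus\phi_0$, with $\phi_l$ irreducible for $l\geqslant1$ and $\phi_0$ discrete. Let $\Delta_l$ be the relative discrete series attached to $\phi_l$. In the Grothendieck group,
\begin{equation}\label{eq:sum}
\sum_\ve I(\phi,\ve)=\sum_{\sigma\in\Pi_{\phi_0}}\Delta_1\times\Delta_2\times\cdots\rtimes\sigma .
\end{equation}
Also $\ell(\phi)=2\sum_{l\geqslant1}\ell(\phi_l)+\ell(\phi_0)$. So (1) follows from Lemmas \ref{lem:induction}, \ref{lem:level}(1) and \ref{lem:DS}(1).

Now let $\ell(\phi)=c^2$, and put $r=|c|-1$. By Frobenius reciprocity, a term on the right of \eqref{eq:sum} contains $\det^c$ only if each $\Delta_l$ has level zero and $\sigma$ contains $\det^c$. By Lemma \ref{lem:DS}(2), $\det^c$ occurs in \eqref{eq:sum} exactly when
\begin{equation}\label{eq:base}
\phi=R_{2r+1}\oplus\dots\oplus R_3\oplus1\oplus\bigoplus_l\big(\sgn|\cdot|^{x_l}\oplus\sgn|\cdot|^{-x_l}\big),
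\end{equation}
and then it occurs once. Condition \eqref{eq:base} says precisely that $\phi^\flat$ is the parameter of $\sigma_c$. On the $p$-adic side, the supercuspidal representation $\sigma_c$ occurs in no standard module other than itself. So it remains to identify, for $\phi$ as in \eqref{eq:base}, the unique label $\ve$ such that $I(\phi,\ve)$ contains $\det^c$.

Labels are compatible with parabolic induction. So $\ve$ restricts to the label of the discrete series in Lemma \ref{lem:DS}(2). By \eqref{eq:label}, its values on $R_{2r+1},\dots,R_3$ are $\epsilon_c,-\epsilon_c,\dots,-\epsilon_c$. Its value on the summand $1$ is their product $(-1)^{r/2}$. This equals $\epsilon_c$, because $c\equiv1\pmod4$. Thus the signs alternate along the whole of $\phi^\flat$, as they do for $\sigma_c$.

Finally supp, for some $l$, that $x_l=0$, so that $\sgn$ is a summand of $\phi$. We must show that $\ve(\sgn)=1$. Consider the limit of discrete series $\sigma'$ of $\Sp_{2r+2}(\R)$ with $\lambda=(r,\dots,1,0)$ and all signs equal to $\epsilon_c$. Its parameter is $\phi_0\oplus\sgn\oplus\sgn$, and its lowest $K$-type is $\det^c$. The module induced from $\sigma'$ and the remaining $\Delta_l$ contains $\det^c$, so $\ve$ is the label of $\sigma'$. By \eqref{eq:label},
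\[\ve(1)\ve(\sgn)=(-1)^r\epsilon_c=\epsilon_c .\]
Since $\ve(1)=\epsilon_c$, we get $\ve(\sgn)=1$. Hence $\ve^\flat$ is defined and is the label of $\sigma_c$.
\end{pf}

\end{document}
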